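\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\med}{\operatorname{med}}
\newcommand{\sh}{\operatorname{sh}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Near-Unimodality and Approximation of Independence Polynomials\\ in Minor-Closed Classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
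The numbers $i_0(G),i_1(G),\dots$ of independent sets of each size form a unimodal sequence when $G$ is a forest. In a general graph the sequence can have exponentially deep valleys. We prove that excluding any fixed minor rules out deep valleys: the sequence of an $n$-vertex $H$-minor-free graph is within a factor $n^{C(H)}$ of a unimodal sequence, and up to its median it is within the same factor of a log-concave one. We also prove that the Glauber dynamics on the independent sets of such a graph mixes in polynomial time at every activity $\lambda\le1$. Hence the number of independent sets has a fully polynomial randomized approximation scheme in every proper minor-closed class. Both results come from a separator theorem for site percolation at density $1/2$. Every large $H$-minor-free graph has two fixed sets, each containing a twentieth of the vertices, that the closed vertices separate with probability bounded away from zero. The proofs use the structure theorem of Robertson and Seymour and involve no computation.
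\end{abstract}

\section{Introduction}\label{sec:intro}

Graphs in this paper are finite and simple, and $V(G)$ is the vertex set of $G$. A graph $H$ is a minor of $G$ if it arises from a subgraph of $G$ by contracting edges; otherwise $G$ is $H$-minor-free. A class of graphs is minor-closed if it contains the minors of its members, and proper if it omits some graph. Forests, planar graphs, the graphs on a fixed surface, graphs of bounded treewidth and linklessly embeddable graphs form proper minor-closed classes.

A set of pairwise nonadjacent vertices is independent. We write $i_k=i_k(G)$ for the number of independent sets with $k$ vertices, and $I(G;x)=\sum_k i_kx^k$ for the independence polynomial. A sequence is unimodal if it is nondecreasing up to some index and nonincreasing afterwards. A positive sequence is log-concave if its logarithm is concave. The median $\med(G)$ is the largest $k$ such that at least half of the independent sets of $G$ have at least $k$ vertices.

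In 1987, Alavi, Malde, Schwenk and Erd\H os showed that the sequence $(i_k)$ can rise and fall in any pattern, and asked whether it is unimodal for forests~\cite{AMSE}. Unimodality holds for claw-free graphs~\cite{Ham,CS} and fails for some bipartite graphs~\cite{BK}. Trees need not have log-concave sequences~\cite{KL,Gal}. In 2026, Fang, Lu, Nevo, Yao and Zheng proved unimodality for all large forests~\cite{FLNYZ}. Zhang and Li then proved it for all forests, and Li, Vallier and Zhang gave a second proof; see~\cite{LVZ}.

Outside forests the failure can be severe. Join $2m$ isolated vertices completely to $m$ disjoint triangles. The resulting graph has independence polynomial
\begin{equation}\label{eq:example}
(1+x)^{2m}+(1+3x)^m-1 .
\end{equation}
When $8$ divides $m$, the coefficients at the ranks $3m/4$ and $m$ are at least $4^m/(2m+1)$, and the coefficient at $7m/8$ is exponentially smaller. Since forests are the graphs with no $K_3$ minor, the forest theorem suggests the following question.

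\begin{question}\label{q:main}
How far from unimodal can $(i_k(G))$ be when $G$ excludes a fixed minor?
\end{question}

The question is tied to sampling. The hard-core measure at activity $\lambda>0$ gives an independent set $S$ the probability $\lambda^{|S|}/I(G;\lambda)$. Its Glauber dynamics repeatedly resamples the state of a uniformly chosen vertex. Each step changes $|S|$ by at most one, so a deep valley is a bottleneck for the dynamics at $\lambda=1$.

A fully polynomial randomized approximation scheme (FPRAS) returns, with probability at least $3/4$, a value within a factor $1\pm\varepsilon$ of the answer, in time polynomial in the input size and $1/\varepsilon$. The number $I(G;1)$ of independent sets can be approximated in polynomial time when the maximum degree is at most $5$~\cite{Wei}. At maximum degree $6$ it has no FPRAS unless $\mathrm{NP}=\mathrm{RP}$~\cite{Sly}. The Glauber dynamics mixes in polynomial time on graphs of bounded treewidth~\cite{EF}. For planar graphs, Goldberg, Jerrum and McQuillan showed that $I(G;\lambda)$ has no FPRAS when $\lambda\ge312$ unless $\mathrm{NP}=\mathrm{RP}$~\cite{GJM}. In 2026, Guo and Zhang gave an FPRAS on planar graphs for $\lambda<1/1443$~\cite{GZ}.

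We treat every excluded minor, at every activity up to and including $1$. Our main results are the following two theorems.

\begin{theorem}[no deep valleys]\label{thm:valley}
For every graph $H$ there is a constant $C$ such that the following holds for every $H$-minor-free graph $G$ with $n\ge2$ vertices.

\textup{(a)} For every $k\ge1$,
\[
i_k\ \ge\ n^{-C}\min\Bigl\{\sum_{j<k}i_j,\ \sum_{j\ge k}i_j\Bigr\}.
\]
In particular, there is a unimodal sequence $(u_k)$ with $i_k\le u_k\le n^Ci_k$ for all $k$.

\textup{(b)} For $0\le k\le\med(G)$, the log-concave sequence $\hat u_k=\inf_{x>0}I(G;x)x^{-k}$ satisfies $i_k\le\hat u_k\le n^Ci_k$.
\end{theorem}

\begin{theorem}[sampling and counting]\label{thm:count}
For every graph $H$ there is a constant $C$ such that the following holds. On every $H$-minor-free graph with $n\ge2$ vertices, and at every $\lambda\in(0,1]$, the Glauber dynamics started from the empty set is within total variation distance $\varepsilon$ of the hard-core measure after $n^C(1+\log(1/\varepsilon))$ steps. On $H$-minor-free graphs there is an FPRAS for $I(G;\lambda)$, for rational $\lambda\in(0,1]$, and an FPRAS for $i_k(G)$, for $k\le\med(G)$.
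\end{theorem}

Together with \eqref{eq:example} and~\cite{Sly}, they give a dichotomy.

\begin{corollary}\label{cor:dich}
The independence sequences in a minor-closed class are unimodal up to a polynomial factor if and only if the class is proper. If $\mathrm{NP}\ne\mathrm{RP}$, the proper classes are also exactly the minor-closed classes in which the number of independent sets has an FPRAS.
\end{corollary}

Both theorems rest on a statement about percolation. Declare each vertex open or closed with probability $1/2$, independently of the others. Disjoint vertex sets $X$ and $Y$ are \emph{separated} if every path from $X$ to $Y$ has a closed interior vertex.

\begin{theorem}[the separator theorem]\label{thm:sep}
For every graph $H$ there are $c>0$ and $n_0$ such that every $H$-minor-free graph with $n\ge n_0$ vertices has disjoint vertex sets $X$ and $Y$, each of size at least $n/20$, that are separated with probability at least $c$.
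\end{theorem}

The sets $X$ and $Y$ do not depend on the random states, and there is no assumption on degrees. The density $1/2$ cannot be raised, because percolation on the triangular lattice is supercritical above it~\cite{Kes}.

The closest earlier results on percolation concern infinite planar graphs. Peled proved a uniform positive lower bound on the critical density for a large class of them~\cite{Pel}. Glazman, Harel and Zelesko proved that at density at most $1/2$ a planar graph has either no infinite open component or infinitely many~\cite{GHZ}. We use their way of producing alternating open and closed arms. Our main tool is a bound on the intersections between components of two independent samples (Lemma~\ref{lem:contact}). It takes the place of planar duality, and it needs only that the minors of the graph are sparse. The other ingredients adapt known methods, which are credited where they appear.

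Section~\ref{sec:prelim} fixes notation and states the structure theorem. Section~\ref{sec:mix} derives Theorems~\ref{thm:valley} and~\ref{thm:count} from Theorem~\ref{thm:sep}. Section~\ref{sec:inputs} proves the estimates on surfaces that Theorem~\ref{thm:sep} needs, and Section~\ref{sec:sep} combines them. Section~\ref{sec:scope} records what is left open.

\section{Preliminaries}\label{sec:prelim}

This section collects the notation and the standard facts that we use.

\subsection{Notation}

A \emph{connected set} is a nonempty vertex set that induces a connected subgraph. Two disjoint sets are \emph{adjacent} if an edge joins them. A graph has a $K_{3,t}$ minor exactly when it has $3+t$ disjoint connected sets such that each of the first three is adjacent to each of the others. By Euler's formula, a graph with $v$ vertices on a surface of Euler genus at most $h$ has at most $3v+3h$ edges and has no $K_{3,2h+3}$ minor.

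\paragraph{Percolation.} We write $\PP$ for the law of the open and closed states. An \emph{open component} of a subgraph $U$ is the vertex set of a component of the graph left from $U$ when its closed vertices are deleted. Closed components are defined in the same way, and they have the same law. An event is decreasing if it is preserved by closing vertices. By Harris's inequality~\cite{Har}, decreasing events are positively correlated.

\paragraph{The hard-core measure.} We write $P_\lambda$ for the hard-core measure and $S$ for the random independent set. For $\lambda\le1$, a vertex lies in $S$ with probability at most $1/2$, whatever the states of the other vertices. For a function $f$ of $S$ put
\[
\cD(f)=\sum_{v\in V(G)}\E\,\Var\bigl(f\mid S\setminus\{v\}\bigr).
\]
The spectral gap of the Glauber dynamics on $n$ vertices is the infimum of $\cD(f)/(n\Var f)$ over nonconstant $f$.

\subsection{The structure theorem of Robertson and Seymour}

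A graph is \emph{$h$-almost-embeddable} if, after the deletion of at most $h$ \emph{apex} vertices, it is a union $G_0\cup G_1\cup\dots\cup G_s$ with $s\le h$ and with the following properties.
\begin{itemize}
\item The graph $G_0$ is embedded in a surface of Euler genus at most $h$.
\item The graphs $G_1,\dots,G_s$, called \emph{vortices}, are vertex-disjoint. They correspond to disjoint closed discs in the surface, each meeting $G_0$ only in vertices on its boundary.
\item If $x_1,\dots,x_m$ are the vertices of $G_0$ on the boundary of the disc of $G_i$, in order, then $V(G_i)\cap V(G_0)=\{x_1,\dots,x_m\}$, and $G_i$ has a path decomposition $(B_1,\dots,B_m)$ with $x_j\in B_j$ and $|B_j|\le h$.
\end{itemize}
In a tree decomposition, the intersection of two neighbouring bags is an \emph{adhesion set}. The \emph{torso} of a bag is the graph it induces, with each of its adhesion sets made into a clique.

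\begin{theorem}[Robertson and Seymour~\cite{RS}]\label{thm:RS}
For every graph $H$ there is an integer $h\ge1$ such that every $H$-minor-free graph has a tree decomposition whose torsos are $h$-almost-embeddable and whose adhesion sets have at most $h$ vertices.
\end{theorem}

\section{The mixing argument}\label{sec:mix}

This section deduces the following inequality from Theorem~\ref{thm:sep}, and deduces the two main theorems from the inequality.

\begin{theorem}[the Poincar\'e inequality]\label{thm:poincare}
For every graph $H$ there is a constant $C_0$ such that $\Var f\le n^{C_0}\cD(f)$ for every $H$-minor-free graph with $n\ge2$ vertices, every $\lambda\in(0,1]$ and every function $f$.
\end{theorem}

\subsection{The proofs from their input}

\begin{proof}[Proof of Theorem~\ref{thm:valley}]
Put $\Gamma=n^{C_0}$, and let $f$ be the indicator of $|S|\ge k$. Only the pairs $J\subset J'$ of independent sets with $|J|=k-1$ and $|J'|=k$ contribute to $\cD(f)$. Such a pair contributes
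\[
\frac{P_\lambda(J)P_\lambda(J')}{P_\lambda(J)+P_\lambda(J')}\le P_\lambda(J'),
\]
and each $J'$ lies in at most $n$ pairs. Theorem~\ref{thm:poincare} therefore gives
\begin{equation}\label{eq:cut}
P_\lambda(|S|<k)\,P_\lambda(|S|\ge k)\le n\Gamma\,P_\lambda(|S|=k)\qquad(0<\lambda\le1).
\end{equation}
One factor on the left is at least $1/2$, so the case $\lambda=1$ is the inequality in (a). For the unimodal sequence take $u_k=\min\{\max_{j\le k}i_j,\max_{j\ge k}i_j\}$.

In (b), the bound $i_k\le\hat u_k$ is clear, $\hat u_0=1$, and $\log\hat u_k$ is concave because it is an infimum of affine functions of $k$. Let $1\le k\le\med(G)$. By continuity there is $\lambda\in(0,1]$ with $P_\lambda(|S|\ge k)=1/2$. For this $\lambda$, \eqref{eq:cut} gives
\begin{equation}\label{eq:atom}
\frac{i_k\lambda^k}{I(G;\lambda)}=P_\lambda(|S|=k)\ge\frac1{4n\Gamma}.
\end{equation}
Hence $\hat u_k\le4n\Gamma i_k$.
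\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
The transition operator is an average of orthogonal projections, so its eigenvalues are nonnegative. Its spectral gap is at least $1/(n\Gamma)$, and $P_\lambda(\emptyset)\ge2^{-n}$. After $T$ steps from the empty set, the total variation distance is therefore at most $2^{n/2}e^{-T/(n\Gamma)}$.

Order the vertices as $v_1,\dots,v_n$. Then $1/I(G;\lambda)$ is the product over $j$ of the probability that $v_j\notin S$ in the graph induced by $v_1,\dots,v_j$. Each factor lies in $[1/2,1]$ and can be estimated by sampling. This is the usual reduction from counting to sampling~\cite{JVV}, and it gives the FPRAS for $I(G;\lambda)$.

The activity in \eqref{eq:atom} is at least $1/(2n)$, because $P_\lambda(|S|\ge1)\le n\lambda$. Raising an activity by a factor of at most $1+1/n$ lowers each probability by a factor of at most $e$. So $P_\lambda(|S|=k)\ge1/(4en\Gamma)$ at one of the $O(n\log n)$ activities $\lambda=(1+1/n)^{-j}\in[1/(2n),1]$. Estimate all these probabilities by sampling, and choose the activity with the largest estimate. Multiplying that estimate by an estimate of $I(G;\lambda)\lambda^{-k}$ gives the FPRAS for $i_k$.
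\end{proof}

\subsection{The two-block inequality}

This subsection turns separation into a variance inequality. Disjoint sets $X$ and $Y$ are \emph{$c$-decoupled} if the conditional laws of $S\cap Y$, given any two possible values of $S\cap X$, are at total variation distance at most $1-c$.

\begin{lemma}[disagreement percolation]\label{lem:disagree}
If $X$ and $Y$ are separated with probability at least $c$, then they are $c$-decoupled at every $\lambda\le1$.
\end{lemma}

\emph{Credit.} This is the argument of van den Berg and Steif~\cite{BS}.

\begin{proof}
Let $S$ and $S'$ be independent samples, conditioned on two given values on $X$, and let $D=(S\triangle S')\setminus X$. Fix $v\notin X$ and the states of all other vertices in both samples. Then $v$ lies in $S$ and in $S'$ independently, with some probabilities $p,p'\le1/2$. So it lies in $D$ with probability $\frac12-2(\frac12-p)(\frac12-p')\le\frac12$. Revealing $D$ one vertex at a time, we can couple it to percolation so that all its vertices are open. Hence the event $\mathcal E$ that no path from $X$ to $Y$ has all its interior vertices in $D$ has probability at least $c$.

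Let $D'$ be the union of the components of $G[D]$ that meet $Y$. On $\mathcal E$, the set $D'$ has no neighbour in $X$, so its outside neighbours lie in neither $S$ nor $S'$. Exchanging $S$ and $S'$ on $D'$ then gives two independent sets with the same values on $X$, the same set $D$ and the same total size. This map is a measure-preserving involution of $\mathcal E$ that exchanges $S\cap Y$ and $S'\cap Y$. The laws of these two sets are therefore at distance at most $1-P(\mathcal E)$.
\end{proof}

\begin{lemma}[two blocks]\label{lem:blocks}
If $X$ and $Y$ are $c$-decoupled, then for every $f$,
\[
\Var f\le\frac2c\bigl(\E\Var(f\mid S\cap X)+\E\Var(f\mid S\cap Y)\bigr).
\]
\end{lemma}

\begin{proof}
Let $\Pi_X$ and $\Pi_Y$ be the two conditional expectations, acting on the functions of mean zero in $L^2(P_\lambda)$. The operator $\Pi_X\Pi_Y\Pi_X$ multiplies $\max f-\min f$ by at most $1-c$, so its eigenvalues are at most $1-c$. Thus $\|\Pi_Y\Pi_X\|\le\rho:=1-c/2$.

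Let $f$ have mean zero, and put $s=\|\Pi_Xf\|^2+\|\Pi_Yf\|^2=\langle f,\Pi_Xf+\Pi_Yf\rangle$. Since $\|\Pi_Xf+\Pi_Yf\|^2\le(1+\rho)s$, the Cauchy--Schwarz inequality gives $s\le(1+\rho)\|f\|^2$. The sum of the two expected conditional variances is $2\|f\|^2-s\ge(c/2)\|f\|^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:poincare}]
We use the bisection method of~\cite{Mar}. Let $\Gamma(n)$ be the least constant such that $\Var f\le\Gamma(n)\cD(f)$ on all $H$-minor-free graphs with at most $n$ vertices and at all $\lambda\le1$. Then $\Gamma(1)=1$.

Given $S\cap X$, the rest of $S$ has the hard-core law of an induced subgraph of $G-X$. Hence $\E\Var(f\mid S\cap X)\le\Gamma(n-|X|)\cD(f)$, and likewise for $Y$. Any two single vertices are $\frac12$-decoupled, so Lemma~\ref{lem:blocks} gives $\Gamma(n)\le8\Gamma(n-1)$. In particular, $\Gamma(n_0)$ is finite. For $n\ge n_0$, Theorem~\ref{thm:sep} and the two lemmas give
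\[
\Gamma(n)\le\max\bigl\{\Gamma(n-1),\ (4/c)\,\Gamma(\lfloor19n/20\rfloor)\bigr\}.
\]
So $\Gamma(n)$ is bounded by a polynomial in $n$.
\end{proof}

\section{The inputs}\label{sec:inputs}

This section constructs a metric on a graph in a surface. In this metric the balls of a large fixed radius have small weight, and with probability bounded below all open components have bounded diameter.

Fix $h\ge1$ and put $t=2h+3$. Throughout the section, $F$ is a graph with at most $h$ specified vertex-disjoint paths, called \emph{rings}. Let $F^+$ be obtained by adding, for each ring, a new vertex adjacent to all its vertices. We assume that $F^+$ embeds in a surface of Euler genus at most $h$. In particular, neither $F$ nor $F^+$ has a $K_{3,t}$ minor. Let $R$ be the set of ring vertices. The rings will represent the vortices, and only the states of the vertices of $F-R$ are used in this section.

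\subsection{The contact bound}

This subsection bounds the number of intersections between the components of two independent samples.

Let $\cF$ be a family of connected sets of $F$. For a subgraph $U$ of $F-R$, let $N_U$ be the number of open components of $U$ that belong to $\cF$. Put
\[
\mu(\cF)=\max_U\E N_U,
\]
and fix a subgraph $U(\cF)$ that attains the maximum. For $C\in\cF$, let $q_\cF(C)$ be the probability that $C$ is an open component of $U(\cF)$, and put $q_\cF(C)=0$ for $C\notin\cF$. The total mass of $q_\cF$ is $\mu(\cF)$.

\begin{lemma}[the contact bound]\label{lem:contact}
For families $\cF$ and $\cF'$ with $\mu=\mu(\cF)$ and $\mu'=\mu(\cF')$,
\[
\sum_{C\cap C'\ne\emptyset}q_\cF(C)\,q_{\cF'}(C')\le3(\mu+\mu')+3h+\sqrt{\mu\mu'}.
\]
\end{lemma}

\emph{Idea.} Compare two independent samples with the open and the closed vertices of a single sample. In a single sample the components are disjoint, so their contacts form a minor. The two situations differ by a covariance, and the maximal choice of $U(\cF)$ makes this covariance small.

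\begin{proof}
Write $U=U(\cF)$ and $U'=U(\cF')$. For $C\in\cF$ with $q_\cF(C)>0$, let $E_C$ be the event that $C$ is an open component of $U$. It depends only on the set $\bar C$ consisting of $C$ and its neighbours in $U$. For $C'\in\cF'$ with $q_{\cF'}(C')>0$, let $E'_{C'}$ be the event that $C'$ is a \emph{closed} component of $U'$, and define $\bar C'$ using $U'$. By symmetry, $\PP(E'_{C'})=q_{\cF'}(C')$. Let $N$ and $N'$ count the events $E_C$ and $E'_{C'}$ that occur.

Given $E_C$, the other open components of $U$ are the open components of $U-\bar C$, and the states there are unconditioned. By maximality,
\[
\E N(N-1)=\sum_Cq_\cF(C)\,\E N_{U-\bar C}\le\mu^2.
\]
Hence $\Var N\le\mu$, and in the same way $\Var N'\le\mu'$.

The events $E_C$ and $E'_{C'}$ are independent when $\bar C\cap\bar C'=\emptyset$. Expanding $\Cov(N,N')$ therefore gives
\begin{equation}\label{eq:cov}
\sum_{\bar C\cap\bar C'\ne\emptyset}q_\cF(C)\,q_{\cF'}(C')
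=\sum_{\bar C\cap\bar C'\ne\emptyset}\PP(E_C\cap E'_{C'})-\Cov(N,N').
\end{equation}
Suppose that both events occur and that $z\in\bar C\cap\bar C'$. If $z$ is open, it lies in $C$ and has a neighbour in $C'$. If $z$ is closed, it lies in $C'$ and has a neighbour in $C$. In both cases $C$ and $C'$ are adjacent.

The $N+N'$ components are disjoint connected sets, so their adjacency graph is a minor of $F$ and has at most $3(N+N')+3h$ edges. The sum on the right of \eqref{eq:cov} is thus at most $3(\mu+\mu')+3h$. Finally, $|\Cov(N,N')|\le\sqrt{\mu\mu'}$.
\end{proof}

\subsection{The short sets}

This subsection constructs the metric. A \emph{chain} from $x$ to $y$ is a nonempty sequence of distinct connected sets in which consecutive sets intersect, the first contains $x$, and the last contains $y$.

\begin{definition}[admissible family]
A family $\cA$ of connected sets of a graph is \emph{admissible} if it contains every single vertex and every edge, and contains every connected subset of each of its members. For $x\ne y$, the distance $d(x,y)$ is the least number of sets in a chain of members of $\cA$ from $x$ to $y$, or $\infty$ if there is no such chain. We put $d(x,x)=0$.
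\end{definition}

Adjacent vertices are at distance $1$, and members of $\cA$ have diameter at most $1$. The ball $B(x,r)=\{y:d(x,y)\le r\}$ contains every chain of at most $r$ members that starts at $x$, so it is connected. For $Z\subseteq V(F)$, the paths into which the rings split when $Z$ is deleted are called \emph{arcs}.

\begin{proposition}[the metric]\label{prop:metric}
For every $M\ge1$ there is an integer $K=K(h,M)\ge h$ with the following property. For every probability measure $w$ on $V(F)$ there are a set $Z$ of at most $3K$ vertices and an admissible family in $F-Z$ such that:

\textup{(a)} the pairs $x\ne y$ with $d(x,y)\le M$ have $(w\otimes w)$-measure at most $2\cdot10^{-4}$;

\textup{(b)} every arc has diameter at most $1$;

\textup{(c)} for every subgraph $U$ of $F-R-Z$, the expected number of open components of $U$ with diameter at least $2$ is less than $K$.
\end{proposition}

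\emph{Credit.} Obtaining a metric by duality from the crossings of multicommodity flows is the method of Biswal, Lee and Rao~\cite{BLR}. Matou\v sek~\cite{Mat} and Lee~\cite{Lee} applied it to intersection graphs of connected sets.

\begin{proof}
Put $\beta=10^{-4}$, $\Lambda=2M$, $a=t+3$ and $b=3t$. Choose an integer $K\ge h$ with $K>10\Lambda^2(ab)^2\beta^{-ab}$.

\emph{Step 1: systems.} A \emph{system} is a probability measure on the connected sets of $F$, of one of three kinds:
\begin{itemize}
\item[(i)] $q_\cF/\mu(\cF)$ for a family with $\mu(\cF)\ge K$;
\item[(ii)] the uniform measure on at least $K$ disjoint edges;
\item[(iii)] the uniform measure on at least $K$ disjoint subpaths of the rings.
\end{itemize}
We claim that any two systems $\nu$ and $\nu'$ satisfy
\begin{equation}\label{eq:sparse}
\sum_{C\cap C'\ne\emptyset}\nu(C)\nu'(C')\le\frac{10}K.
\end{equation}
For two systems of kind (i), this is Lemma~\ref{lem:contact}. Under any system, the sets containing a given vertex have mass at most $1/K$, which settles the case where one system has kind (ii). Sets from systems of kinds (i) and (iii) never meet. If two subpaths of a ring meet, one contains the first vertex of the other, which gives the bound $2/K$ for two systems of kind (iii).

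There are finitely many systems. By bilinearity, \eqref{eq:sparse} also holds on their convex hull $\mathcal N$.

\emph{Step 2: flows.} Fix $\nu\in\mathcal N$. A \emph{flow} gives nonnegative masses to the triples $(x,y,\gamma)$, where $\gamma$ is a chain from $x$ to $y$. We require that the triples with ends $(x,y)$ have total mass at most $w(x)w(y)$, and that the triples whose chain uses the set $C$ have total mass at most $\Lambda\nu(C)$. We claim that every flow has total mass less than $\beta$.

Suppose not. Sample $x_1,\dots,x_a,y_1,\dots,y_b$ independently from $w$. Independently for each pair $(i,j)$, choose a chain from $x_i$ to $y_j$ with probability equal to its mass divided by $w(x_i)w(y_j)$, and choose no chain with the remaining probability. Two applications of Jensen's inequality show that all $ab$ chains are chosen with probability at least $\beta^{ab}$.

If $i\ne i'$ and $j\ne j'$, the choices for $(i,j)$ and $(i',j')$ are independent. By \eqref{eq:sparse}, the probability that both chains are chosen and their unions meet is at most $10\Lambda^2/K$. By the choice of $K$, there is an outcome in which all chains are chosen and no two such unions meet. Take a path $P_{ij}$ from $x_i$ to $y_j$ in the union of each chain.

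Identify the indices $i$ with the vertices of $K_{3,t}$, and the indices $j$ with its edges. For a vertex $v$ on the side of size $t$, let $B_v$ be the union of the paths $P_{ve}$ over the edges $e$ at $v$. These are disjoint connected sets. Let $u$ be on the other side and let $e=uv$. The path $P_{ue}$ ends in $B_v$ and misses $B_{v'}$ for $v'\ne v$. Its first vertex $x_u$ is not in $B_v$, since it also lies on $P_{ue'}$ for another edge $e'$ at $u$. Let $A_u$ be the union, over the edges $e=uv$, of the initial segment of $P_{ue}$ that ends just before $B_v$. The sets $A_u$ and $B_v$ form a $K_{3,t}$ minor of $F$, a contradiction.

\emph{Step 3: lengths.} Let $\ell$ give each connected set a length in $[0,1]$, and let $d_\ell(x,y)$ be the least total length of a chain from $x$ to $y$. Put
\[
\Psi(\ell,\nu)=\Lambda\sum_C\nu(C)\ell(C)+\sum_{x,y}w(x)w(y)\max\{0,1-d_\ell(x,y)\}.
\]
By linear programming duality, $\min_\ell\Psi(\ell,\nu)$ is the largest total mass of a flow, so it is less than $\beta$. The function $\Psi$ is convex in $\ell$ and affine in $\nu$. The minimax theorem gives a single $\ell$ with $\Psi(\ell,\nu)\le\beta$ for all $\nu\in\mathcal N$. If there is no system, take $\ell=1$.

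Call a connected set \emph{short} if its length is less than $1/\Lambda$, and \emph{long} otherwise. The first term of $\Psi$ shows that no system is supported on long sets. The second shows that the pairs joined by a chain of at most $M$ short sets have measure at most $2\beta$.

\emph{Step 4: the set $Z$.} A maximal matching of long edges has fewer than $K$ edges. Put their ends in $Z$. Next walk along each ring, and cut off the current segment as soon as it is long. This produces disjoint long subpaths, so there are fewer than $K$ in total. Put their last vertices in $Z$. Now $|Z|\le3K$, every edge of $F-Z$ is short, and every arc lies in a short set.

Let $\cA$ consist of the single vertices of $F-Z$ and the connected sets of $F-Z$ that lie in a short set. It is admissible and satisfies (a) and (b). A connected set of diameter at least $2$ is long. The family $\cF$ of long sets has $\mu(\cF)<K$, since otherwise it would define a system of kind (i). This gives (c).
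\end{proof}

\subsection{The partitions}

This subsection shows that the balls of a given radius can be enclosed in cells of bounded diameter.

\begin{lemma}[four partitions]\label{lem:partition}
Let $d$ be the metric of an admissible family in a graph with no $K_{3,t}$ minor, and let $r\ge1$ be an integer. There are four partitions of the vertex set into connected \emph{cells} of diameter at most $78tr$ such that every ball of radius $r$ lies in a cell of one of them.
\end{lemma}

\emph{Credit.} The proof is the slicing argument of Klein, Plotkin and Rao~\cite{KPR}. For related statements on intersection graphs, see~\cite{Lee,Dav}.

\begin{proof}
Put $L=6r$. For a connected set $Q$, let $d_Q\ge d$ be the metric on $Q$ defined by the members of $\cA$ inside $Q$. To \emph{slice} $Q$ with offset $o\in\{0,3r\}$, fix a root $z\in Q$ and take the components of the slabs
\[
\{x\in Q:\ jL+o\le d_Q(z,x)<(j+1)L+o\},\qquad j\in\mathbb Z.
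\]
Slice each component of the graph, and then slice each resulting set. The two choices of offset in each round give four partitions. On a ball of radius $r$ inside $Q$, the values of $d_Q(z,\cdot)$ lie among $2r+1\le3r$ consecutive integers. So for one of the two offsets the ball is not split. Applying this in both rounds proves the statement about balls.

Let $Q_1$ be a component of a first-round slab $\{a\le d(z_0,\cdot)<a+L\}$. Put $g=d_{Q_1}(z_1,\cdot)$, where $z_1$ is the root of $Q_1$, and let $Q_2$ be a component of a second-round slab $\{b\le g<b+L\}$. If $a\le0$ or $b\le4L$, then $Q_2$ has diameter at most $10L$. Otherwise the sets
\[
A=\{x:d(z_0,x)<a\},\qquad B=\{x\in Q_1:g(x)\le b-4L\}
\]
and $Q_2$ are disjoint and connected. For each $x\in Q_2$ we find a connected set $P(x)\subseteq B(x,6L)$ that is disjoint from these three sets and adjacent to each.

Walk from $x$ towards $z_1$ through the sets of a shortest chain in $Q_1$, until $B$ is first reached. This uses at most $5L$ sets. Keep the part of the walk strictly between its last visit to $Q_2$ and its arrival in $B$. Since $g$ changes by at most $1$ along an edge, this part contains a vertex $y$ with $g(y)=b-2L$.

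Next walk from $y$ towards $z_0$ through the sets of a shortest chain, and stop just before the first vertex in $A$. This uses at most $L$ sets. The walk stays in the first-round slab, and hence in $Q_1$. Since $\cA$ is closed under connected subsets, the walk stays within $d_{Q_1}$-distance $L$ of $y$, so it avoids $B$ and $Q_2$. Let $P(x)$ be the union of the two pieces.

If $Q_2$ had diameter greater than $13Lt=78tr$, then, being connected, it would contain $t$ vertices at pairwise distance at least $13L$. Their sets $P(x)$ would be disjoint, and with $A$, $B$ and $Q_2$ they would form a $K_{3,t}$ minor.
\end{proof}

The \emph{core} of a cell $Q$ is the set of $x$ with $B(x,r)\subseteq Q$. Every vertex lies in some core, and distinct cores of the same partition are at distance greater than $r$.

\subsection{The open components}

This subsection passes from the expectation bound in Proposition~\ref{prop:metric}(c) to a bound on all open components at once. Fix $K$, $Z$ and $d$ as in that proposition, and put $F_0=F-R-Z$.

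For a connected set $Q$ of $F-Z$, an \emph{open arm} of $Q$ is an open component of $F_0-Q$ that contains a neighbour of $Q$ and a vertex at distance at least $3$ from $Q$. Closed arms are defined in the same way. Every arm has diameter at least $2$.

\begin{lemma}[arms]\label{lem:arms}
There is $c_1=c_1(h,K)\in(0,1/2]$ such that every connected set $Q$ of $F-Z$ has no open arm with probability at least $c_1$.
\end{lemma}

\emph{Credit.} Splitting the boundary into intervals that each carry arms of both states follows Glazman, Harel and Zelesko~\cite{GHZ}.

\begin{proof}
Put $m=4tK^2$, $\theta=1/(4m)$ and $c_1=(\theta/2)^m$. Contract $Q$ to a vertex $x$ in the surface, deleting loops and parallel edges. The edges at $x$ put the neighbours of $Q$ in $F_0-Q$ in a cyclic order. For a set $J$ of these neighbours let
\[
\kappa(J)=-\log\PP(\text{no open arm meets }J).
\]
The function $\kappa$ is subadditive by Harris's inequality, and it is at most $\log2$ on a single vertex.

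Suppose the lemma fails, so that $\kappa$ exceeds $m\log(2/\theta)$ on the set of all these neighbours. Going around $x$, cut off successive minimal intervals with $\kappa\ge\log(1/\theta)$. Each has $\kappa<\log(2/\theta)$, so we obtain at least $m$ of them. Keep $m$. By symmetry and the union bound, with probability at least $1-2m\theta=1/2$ each of them meets both an open arm and a closed arm.

An open arm and a closed arm cannot both meet $t$ of the intervals. To see this, subdivide the edges at $x$ close to $x$, and join consecutive new vertices within each interval. The graph is still embedded in the surface. The $t$ intervals become disjoint paths, each adjacent to $x$ and to the two arms. This is a $K_{3,t}$ minor.

Let $N$ and $N'$ be the numbers of open and closed arms. With probability at least $1/2$ we thus have $NN'\ge m/t=4K^2$, and so $N+N'\ge4K$. Since $\E N=\E N'$, this gives $\E N\ge K$, contrary to Proposition~\ref{prop:metric}(c).
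\end{proof}

Put $M_1=156t+2$. This constant does not depend on $M$ or $K$.

\begin{proposition}[small components]\label{prop:small}
With probability at least $c_1^{8K}$, every open component of $F_0$ has diameter at most $M_1$.
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:partition} to $F-Z$ with $r=2$. For a cell $Q$, let $E_Q$ be the event that an open path in $F_0$ joins the core of $Q$ to a vertex at distance at least $3$ from $Q$. If no $E_Q$ occurs, every open component has diameter at most $156t+2$.

After its last visit to $Q$, such a path lies in an open arm. Hence $\PP(E_Q)\le1-c_1$. Until it first reaches distance $2$ from its starting vertex, the path stays in $Q$. So on $E_Q$ the subgraph of $F_0$ induced by the vertices in $Q$ has an open component of diameter at least $2$. Apply Proposition~\ref{prop:metric}(c) to the disjoint union of these subgraphs over the cells of one partition, and sum over the four partitions. This gives $\sum_Q\PP(E_Q)\le4K$.

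By concavity of $\log(1-u)$, we have $1-u\ge c_1^{2u}$ for $0\le u\le1-c_1$. By Harris's inequality, no $E_Q$ occurs with probability at least $\prod_Q(1-\PP(E_Q))\ge c_1^{8K}$.
\end{proof}

\subsection{The rings}

This subsection allows paths to travel freely along the rings. Let $W$ be the subgraph of $F-Z$ induced by its ring vertices and the open vertices of $F_0$. Put $M_2=3M_1+6$.

\begin{lemma}[cutting the rings]\label{lem:rings}
Suppose that every open component of $F_0$ has diameter at most $M_1$. Then there is a set $Z'$ of at most $(3K+h)^2ht$ ring vertices such that every connected set of $W-Z'$ has diameter at most $M_2$.
\end{lemma}

\begin{proof}
There are at most $3K+h$ arcs. Let $J$ and $J'$ be arcs at distance greater than $M_1+2$. Every path in $W$ from $J$ to $J'$ contains a ring vertex outside $J\cup J'$. Choose a minimal set $Z_{JJ'}$ of such ring vertices that meets all these paths.

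By minimality, every vertex of $Z_{JJ'}$ is adjacent to the two components of $W-Z_{JJ'}$ that contain $J$ and $J'$. If $t$ of these vertices lay on one ring, then these two components and the vertex of $F^+$ added for that ring would give a $K_{3,t}$ minor. Hence $|Z_{JJ'}|<ht$. Let $Z'$ be the union of all the sets $Z_{JJ'}$.

A connected set of $W-Z'$ with no ring vertex has diameter at most $M_1$. In any other connected set, each vertex is within distance $M_1+1$ of a ring vertex of the set. Two such ring vertices lie in arcs at distance at most $M_1+2$, so they are within distance $M_1+4$ of each other. The diameter is therefore at most $3M_1+6$.
\end{proof}

\section{The separator theorem}\label{sec:sep}

This section proves Theorem~\ref{thm:sep} by applying Section~\ref{sec:inputs} to the central torso of the decomposition.

\begin{proof}[Proof of Theorem~\ref{thm:sep}]
Take $h$ from Theorem~\ref{thm:RS}, and $t$, $M_1$ and $M_2$ from Section~\ref{sec:inputs}. Then put, in this order,
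\[
r=M_2+4,\qquad M=78tr,\qquad K=K(h,M),\qquad \varepsilon=\frac{10^{-4}}{Kh}.
\]
These constants depend only on $H$. Let $G$ be $H$-minor-free with $n$ vertices, where $n$ is large in terms of them.

\emph{Step 1: the central bag.} As in every tree decomposition, some bag $B$ has the property that each component of $G-B$ has at most $n/2$ vertices. Call these components \emph{branches}. The neighbours of a branch lie in one adhesion set, so they form a clique of size at most $h$ in the torso of $B$.

The \emph{load} of $u\in B$ is $1$ plus the total size of the branches adjacent to $u$. The loads sum to at most $hn$. Let $Z_0$ consist of the apex vertices of the torso and the vertices of load greater than $\varepsilon n$. Then $|Z_0|\le h+h/\varepsilon$.

A branch is \emph{free} if all its neighbours lie in $Z_0$. Suppose that the free branches have at least $n/10$ vertices in total. Then some union $X$ of free branches has between $n/10$ and $n/2$ vertices. Put $Y=V(G)\setminus(X\cup Z_0)$. These sets are separated whenever $Z_0$ is closed, and the theorem follows.

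Otherwise let $V'$ be the set of vertices outside $Z_0$ and outside the free branches, so that $|V'|\ge4n/5$. Give each $v\in V'$ an \emph{anchor} $a(v)\in B\setminus Z_0$. It is $v$ itself if $v\in B$, and otherwise it is a neighbour of the branch containing $v$. No vertex is the anchor of more than $\varepsilon n$ vertices.

\emph{Step 2: the surface graph.} Write the torso, without its apex vertices, as $G_0\cup\dots\cup G_s$. Form $F$ from $G_0$ by joining, for each vortex, its boundary vertices $x_1,\dots,x_m$ into a path in this order. These paths are the rings. The new edges and vertices of $F^+$ can be drawn inside the discs, so Section~\ref{sec:inputs} applies to $F$.

Give each non-apex vertex $u\in B$ a \emph{shadow} $\sh(u)\subseteq V(F)$. If $u$ lies in no vortex, put $\sh(u)=\{u\}$. If $u$ lies in a vortex, put $\sh(u)=\{x_j:u\in B_j\}$, which is a subpath of its ring. Every vertex of $F$ lies in at most $h$ shadows, and $u\in\sh(u)$ whenever $u\in V(F)$. If two non-apex vertices are adjacent in the torso, their shadows intersect or are adjacent in $F$.

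For $v\in V'$, choose $\pi(v)\in\sh(a(v))$. Let $w$ be the law of $\pi(v)$ for a uniform $v\in V'$. Each vertex of $F$ has weight at most $2h\varepsilon=2\cdot10^{-4}/K$.

\emph{Step 3: the two sets.} Take $Z$ and $d$ from Proposition~\ref{prop:metric}. Then $w(Z)\le6\cdot10^{-4}$. Apply Lemma~\ref{lem:partition} to $F-Z$ with radius $r$. In one of the four partitions, the cores have total weight greater than $0.24$.

Each core has diameter at most $M$. By Proposition~\ref{prop:metric}(a) and the bound on single vertices, the square of its weight is at most $4\cdot10^{-4}$, so its weight is at most $0.02$. We can therefore group these cores into two sets $X_0$ and $Y_0$, each of weight at least $0.1$. They satisfy $d(X_0,Y_0)>r$.

Let $Z_1$ be the set of vertices whose shadow meets $Z$, so that $|Z_1|\le3Kh$. Put
\[
X=\{v\in V':\pi(v)\in X_0,\ a(v)\notin Z_1\},\qquad
Y=\{v\in V':\pi(v)\in Y_0,\ a(v)\notin Z_1\}.
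\]
These sets are disjoint, and each has at least $0.08n-3Kh\varepsilon n\ge n/20$ vertices.

\emph{Step 4: the event.} First reveal the states of the vertices of $F_0=F-R-Z$. By Proposition~\ref{prop:small} and Harris's inequality, with probability at least $2^{-|Z_0|}c_1^{8K}$ all open components of $F_0$ have diameter at most $M_1$ and all vertices of $Z_0\cap V(F_0)$ are closed. On this event take $Z'$ from Lemma~\ref{lem:rings}, and let $Z_2$ be the set of vertices whose shadow meets $Z'$. Then $|Z_2|\le(3K+h)^2h^2t$.

The vertices of $Z_1$, $Z_2$ and $Z_0\setminus V(F_0)$ lie outside $F_0$, so their states have not been revealed. Hence, with probability at least a constant $c>0$ depending only on $H$, the conclusion of Lemma~\ref{lem:rings} holds and $Z_0\cup Z_1\cup Z_2$ is closed. We show that $X$ and $Y$ are then separated.

\emph{Step 5: paths.} Suppose that a path of $G$ from $x\in X$ to $y\in Y$ has all its interior vertices open. Let $u_1,\dots,u_l$ be its interior vertices in $B$, in order, where $l\ge0$. Put $u_0=a(x)$ and $u_{l+1}=a(y)$. Since the neighbours of a branch form a clique, consecutive terms of $u_0,\dots,u_{l+1}$ are equal or adjacent in the torso.

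No term lies in $Z_0\cup Z_1$. So each shadow $\sh(u_i)$ lies in $F-Z$ and is a single vertex or part of an arc. It therefore has diameter at most $1$, and consecutive shadows are at distance at most $1$.

The vertices $u_1,\dots,u_l$ are open, so they also avoid $Z_2$. If $l\ge1$, the union of their shadows is thus a connected set of $W-Z'$, and it has diameter at most $M_2$. In all cases $d(\pi(x),\pi(y))\le M_2+4=r$. This contradicts $d(X_0,Y_0)>r$.
\end{proof}

\section{The scope of the results}\label{sec:scope}

Theorem~\ref{thm:valley} does not give exact unimodality. Some factor greater than $1$ is needed in general, since every graph in \eqref{eq:example} excludes some minor. We have not decided whether $n^C$ can be replaced by a constant depending on $H$, or whether all planar graphs have unimodal independence sequences.

The exponents are very large, and we have made no attempt to reduce them. The restriction $\lambda\le1$ enters through Lemma~\ref{lem:disagree}, where it gives the density $1/2$ at which open and closed vertices have the same law. By~\cite{GJM}, some upper bound on $\lambda$ is necessary in Theorem~\ref{thm:count} unless $\mathrm{NP}=\mathrm{RP}$. We do not determine the threshold.

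\end{document}
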